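\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\les}{\lesssim}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bra}[1]{\langle #1\rangle}
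\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\nr}{\mathrm{near}}
\newcommand{\rad}{\mathrm{rad}}

\begin{document}
\title[Maxwell-Dirac system without weights]{Modified scattering for the Maxwell-Dirac system without spatial weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove global existence and modified scattering for the (1+3) dimensional massive Maxwell-Dirac system with small data that carry no spatial weight. Apart from Sobolev regularity, the only assumption on the spinor is that the Coulomb potential of its momentum density is small. This condition is invariant under translations and under the free flow, and its exponent is optimal. The Maxwell data are measured in a translation invariant norm of $L^1$ type. The proof uses interaction Morawetz estimates in place of vector fields and time decay. The phase correction is the line integral of the potential, and the resulting asymptotic formula holds in every gauge.
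\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Maxwell-Dirac system}
We study the Maxwell-Dirac system on $\R^{1+3}$, with the mass normalized to one:
\begin{equation}\label{md}
i\al^\mu\mathbf D_\mu\psi=\beta\psi,\qquad \p^\nu F_{\mu\nu}=\bra{\psi,\al_\mu\psi}.\tag{MD}
\end{equation}
The unknowns are a spinor $\psi:\R^{1+3}\to\C^4$ and a real potential $A=(A_0,\bA)$. Here $\mathbf D_\mu=\p_\mu-iA_\mu$, $F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu$ and $\bra{f,g}=f^\dagger g$. Indices are moved with ${\rm diag}(-1,1,1,1)$. We have $\al^0=I_4$, and $\al^1,\al^2,\al^3,\beta$ are anticommuting Hermitian matrices with square $I_4$. The charge $\|\psi(t)\|_{L^2}^2$ is conserved, and \eqref{md} is invariant under the gauge transformations $(\psi,A)\mapsto(e^{i\Xi}\psi,A+d\Xi)$.

We work in the Coulomb gauge $\nabla\cdot\bA=0$. Put $D=-i\nabla$, $H_0=\al\cdot D+\beta$ and $\cA=A_0+\al\cdot\bA$, and let $\bP$ be the projection onto divergence free fields. The Cauchy problem reads
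\begin{equation}\label{maineq}
\left\{\begin{aligned}
&i\p_t\psi=H_0\psi-\cA\psi,\qquad A_0=\Delta^{-1}|\psi|^2,\qquad(\p_t^2-\Delta)\bA=\bP\bra{\psi,\al\psi},\\
&(\psi,\bA,\p_t\bA)(0)=(\psi_0,a,\dot a).
\end{aligned}\right.
\end{equation}
The fields $a\in\dot H^1$ and $\dot a\in L^2$ are real and divergence free. There is no other constraint.

\subsection{Previous works}
Local well-posedness almost down to the charge class is due to D'Ancona, Foschi and Selberg \cite{DFS}. Global solutions for small, smooth and localized data were constructed by Georgiev \cite{G}, by Flato, Simon and Taflin \cite{FST}, who also developed a modified scattering theory, and by Psarelli \cite{Ps}.

The closest works are those of Cho and Lee \cite{CL} and of Herr, Ifrim and Spitz \cite{HIS}. Both prove modified scattering in the Lorenz gauge, with energy bounds that grow like a small power of $t$. In \cite[Theorem 1.1]{CL} the data are small in $H^{70}$ and in Sobolev spaces with weights up to $\bra x^3$, and $\bra\xi^{20}|\xi|^{1/2}\widehat{\psi_0}$ is small in $L^\infty$. The Coulomb gauge is left open there. In \cite{HIS} nine derivatives suffice, again with weights up to $|x|^3$. For charged solutions with such decay the phase correction cannot be omitted \cite{CL2}.

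Spatial weights are also assumed in the results on related long-range models in three dimensions. See \cite{CKLY} for vanishing magnetic field, \cite{FWY} for the Maxwell-Klein-Gordon system, \cite{IP,Bo} for wave-Klein-Gordon and Dirac-wave systems, and \cite{PX} for the Hartree equation. In dimensions $d\ge4$, Gavrus and Oh \cite{GO} treated the massless system without weights. In dimension three, smallness in Sobolev spaces alone cannot imply dispersion, because Comech and Stuart \cite{CS} constructed arbitrarily small solitary waves.

\subsection{Main Theorem}
Let $P_\lam$, $\lam\in2^\Z$, be the Littlewood-Paley projections, and let $\|f\|_Y:=\int\|f\|_{L^2(B(x,1))}dx$. We measure the data by
\begin{align*}
\|f\|_{\bf D}&:=\|f\|_{H^{40}}+\sup_{\xi\in\R^3}\bigg(\int_{\R^3}\frac{\bra\zeta^{80}|\widehat f(\zeta)|^2}{|\xi-\zeta|}\,d\zeta\bigg)^{1/2},\\
\|(a,\dot a)\|_{\bf M}&:=\sup_{\lam}\lam\bra\lam^{39}\|P_\lam(\nabla a,\dot a)\|_Y .
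\end{align*}
For $\theta\in\{+,-\}$ let $\Pi_\theta=\frac12(I_4+\theta H_0/\bra D)$. We denote the group velocity and the line integral of the potential by
\[
v(\xi):=\frac{\xi}{\bra\xi},\qquad S(t,x):=\int_0^1(tA_0+x\cdot\bA)(\tau t,\tau x)\,d\tau .
\]

\begin{thm}\label{mainthm}
There is $\ve_0>0$ such that the following holds whenever
\begin{equation}\label{small}
\ve:=\|\psi_0\|_{\bf D}+\|(a,\dot a)\|_{\bf M}\le\ve_0 .
\end{equation}
\begin{itemize}
\item[(i)] The problem \eqref{maineq} has a unique solution with $(\psi,\nabla_{t,x}\bA)\in C([0,\infty);H^{40}\times H^{39})$. It satisfies
\[
\sup_{t\ge0}\big(\|\psi(t)\|_{H^{40}}+\|\nabla_{t,x}\bA(t)\|_{H^{39}}\big)+\|\psi\|_{L^4([0,\infty)\times\R^3)}\les\ve ,
\]
and $\|\psi(t)\|_{L^\infty}+\|A(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\item[(ii)] Let $B_\theta(t,\xi):=S(t,\theta tv(\xi))$. There are solutions of $i\p_t\psi^\infty=H_0\psi^\infty$ and $(\p_t^2-\Delta)\bA^\infty=0$ such that, for $\frac12<k\le40$ and $t\to\infty$,
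\begin{gather}
\big\|\Pi_\theta\psi(t)-e^{iB_\theta(t,D)}\Pi_\theta\psi^\infty(t)\big\|_{H^{40}}\to0,\label{sc-d}\\
\|\nabla_{t,x}(\bA-\bA^\infty)(t)\|_{\dot H^{k-1}}+\|A_0(t)\|_{\dot H^k}\to0.\label{sc-m}
\end{gather}
\item[(iii)] There are $f_\pm\in L^2(\R^3)$, supported in the unit ball, such that
\begin{equation}\label{sc-x}
\Big\|\psi(t,x)-t^{-\frac32}e^{iS(t,x)}\sum_\theta e^{-i\theta\sqrt{t^2-|x|^2}}f_\theta(x/t)\Big\|_{L^2_x}\to0 .
\end{equation}
The same formula holds for every gauge transform of the solution, in particular in the Lorenz gauge.
\end{itemize}
\end{thm}

In the norm $\|\cdot\|_{\bf D}$ the singularity $|\xi-\zeta|^{-1}$ cannot be replaced by a lower power, and the second term has to be small rather than bounded.

\begin{prop}\label{sharp}
There is a sequence of nonzero solitary waves $(e^{-i\omega_nt}\phi_n(x),A^{(n)}(x))$ of \eqref{maineq} such that $\|\phi_n\|_{\bf D}$ is bounded and, for all $0\le b<1$ and $p>\frac32$,
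\[
\|\phi_n\|_{W^{40,p}}+\sup_\xi\int\frac{\bra\zeta^{80}|\widehat{\phi_n}(\zeta)|^2}{|\xi-\zeta|^{b}}d\zeta+\|(\bA^{(n)},0)\|_{\bf M}\to0 .
\]
\end{prop}

\begin{rem}
$(1)$ The inequalities of Hardy, Sobolev and H\"older give
\begin{equation}\label{embed}
\sup_\xi\big\||\xi-\cdot|^{-\frac12}\widehat f\,\big\|_{L^2}\les\min\Big(\||x|^{\frac12}f\|_{L^2},\ \|f\|_{L^{3/2}},\ \|\widehat f\|_{L^\infty}^{\frac13}\|f\|_{L^2}^{\frac23}\Big).
\end{equation}
Thus the theorem covers spinors that are small in $\bra x^{-1/2}H^{40}$ or in $H^{40}\cap W^{40,3/2}$. By the third bound, applied on dyadic shells, it also covers the spinor hypothesis of \cite{CL} with all weighted norms deleted. The norm $\|\cdot\|_{\bf D}$ depends only on $|\widehat f|$, so it implies no rate of decay in $x$.

$(2)$ The norm $\|\cdot\|_{\bf M}$ is translation invariant and admits potentials with $|x|^{-1}$ tails. Lorenz gauge data correspond to the Coulomb gauge data $(e^{-i\Delta^{-1}\nabla\cdot a}\psi_0,\bP a,\bP\dot a)$. These satisfy \eqref{small} under the hypothesis of \cite{CL}, by interpolation and $\|f\|_Y^2\les\|f\|_{L^2}\|\bra x^3f\|_{L^2}$.

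$(3)$ In \cite{CL} the potential in the phase is cut off at low frequency. Such a cut-off changes $B_\theta$ by a function that converges almost everywhere; see Section \ref{sec:conv}.

$(4)$ Unlike \cite{CL,HIS}, we give no rate of decay or of convergence. Even free solutions have no uniform decay rate on the class \eqref{small}. We use more derivatives than \cite{HIS} and have not tried to minimize their number. Maxwell data that merely have finite energy are not covered.
\end{rem}

\subsection{Main idea}
Under \eqref{small} the solution may focus at arbitrarily late times, so we use only space-time integrals. We show that each dyadic piece of the potential is integrable along the motion of the charge. The sum over the low frequencies diverges, which is the long-range effect. However, a slowly varying real potential enters the equation for the density of a frequency localized piece of $\psi$ only through commutators, and these can be summed.

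The potential is split into a near field and a radiation field. The near field is bilinear in $\psi$. Two pieces of $\psi$ with charges $c^2,c'^2$ and relative velocity $\de$ interact through it with total strength $c^2c'^2/\de$. Summing over one of the pieces gives the Coulomb potential of the momentum density, which is why this quantity appears in \eqref{small}. The radiation field is a superposition of spherical shells of finite total mass, and is controlled by the flux of charge through light cones. For the asymptotics, a Morawetz estimate with an expanding weight shows that the profile is concentrated in $|x|\les t^{1/100}$. This suffices to compare the solution with a modified free wave.

Interaction Morawetz estimates originate in \cite{CKSTT}, and their directional bilinear form in \cite{PV}. The idea of combining them with frequency envelopes in a bootstrap for non-localized data is due to Ifrim and Tataru \cite{IT}, who treated one-dimensional cubic problems. We also use the first step of the Foldy-Wouthuysen transformation \cite{FW} and a normal form in the sense of Shatah \cite{Sh}. The latter is applied to a linearized version of the gauge invariant two-point function familiar from physics. Section \ref{sec:dirac} adapts the method of propagation observables from linear long-range scattering \cite{DG}.

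\subsection{Organization of paper}
Section \ref{sec:pre} contains the two normal forms. In Section \ref{sec:lin} we state the a priori assumptions and prove the transport estimates, and in Section \ref{sec:non} the multilinear estimates. Section \ref{sec:main} reduces global existence to two propositions, proved in Sections \ref{sec:energy} and \ref{sec:conc}, and contains the proof of Proposition \ref{sharp}. Sections \ref{sec:dirac} and \ref{sec:maxwell} treat the asymptotic behavior.

\subsection{Notations}
\begin{enumerate}
\item (Parameters) We fix $s=40$ and write $\|\cdot\|_p$ for the norm of $L^p_x$. In sums, $\lam,\ka,r,r',\ell$ range over $2^\Z$ and $M,N$ over $\{1,2,4,\dots\}$. The letter $c$ denotes small constants.
\item (Littlewood-Paley operators) The cut-off $\chi\in C_0^\infty(B(0,2))$ is radial, nonincreasing and equal to $1$ on $B(0,1)$. We set $P_{\le\lam}=\chi(D/\lam)$ and $P_\lam=P_{\le\lam}-P_{\le\lam/2}$. For spinors, $f_1=P_{\le1}f$ and $f_N=P_Nf$ if $N\ge2$. We put $\varphi_r(x)=r^3\bra{rx}^{-20}$.
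\item (Averages) $L(f_1,\dots,f_k)(x)=\int\prod_jf_j(x+y_j)\,dm(y)$ for some probability measure $m$ independent of $t$. If $|f|$ is bounded by a sum or an integral of nonnegative functions, we split $f$ in the same proportions without further comment.
\item (Local norms) We set $f^\sharp(x)=\|f\|_{L^2(B(x,1))}$, so that $\|f\|_Y=\|f^\sharp\|_1\gtrsim\|f\|_1+\|f\|_2$. If $f$ has frequencies $\les M$, then
\begin{equation}\label{bern}
\|f\|_{L^\infty(B(x,1))}\les M^{3/2}L(f^\sharp)(x).
\end{equation}
\end{enumerate}

\section{Preliminaries}\label{sec:pre}

\subsection{Set up for the Maxwell-Dirac system}
The field $Z:=\bA+i|D|^{-1}\p_t\bA$ solves
\begin{equation}\label{eqZ}
(\p_t+i|D|)Z=i|D|^{-1}\bP\bra{\psi,\al\psi}.
\end{equation}
Let $Z_\lam=P_\lam Z$ and $U_\lam=(P_\lam A_0,Z_\lam)$. In this section we suppose that $\|U_\lam\|_\infty\les\lam\bra\lam^{-2}$.

To remove the coupling between $\Pi_+\psi$ and $\Pi_-\psi$ at leading order, we define
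\[
\psi^\flat:=\tfrac12H_0^{-1}(\al\cdot\bA\,\psi),\qquad u:=\Big(\Pi_+(\psi-\psi^\flat),\ \overline{\Pi_-(\psi-\psi^\flat)}\Big),\qquad h:=(\psi,u).
\]
With $\sigma={\rm diag}(I_4,-I_4)$ we introduce the symmetric operator
\[
\cV[A]:=-\sigma\big(A_0+\tfrac12\bA\cdot v(D)+\tfrac12v(D)\cdot\bA\big).
\]

\begin{lemma}\label{lem:u}
We have $i\p_tu=\bra Du+\cV[A]u+\cE$, where
\begin{equation}\label{errE}
|\cE_N|\les\sum_{\max(\lam,M)\gtrsim N}\frac\lam N\,L(|U_\lam|,|h_M|).
\end{equation}
\end{lemma}

\begin{proof}
Let $b=\al\cdot\bA$. Then $bH_0+H_0b=2\bA\cdot D-i\al^k\p_kb$. Since $\nabla\cdot\bA=0$, it follows that
\[
(i\p_t-H_0)(\psi-\psi^\flat)=-A_0\psi-H_0^{-1}D_j(A_j\psi)-\tfrac12H_0^{-1}\big[(i\p_tb-i\al^k\p_kb-b\cA)\psi\big].
\]
We apply $\Pi_\theta$, use $\Pi_\theta H_0^{-1}D_j=\theta v_j(D)\Pi_\theta$, and conjugate the equation for $\theta=-$. This gives the equation for $u$. Up to conjugation and multipliers of order zero, $\cE$ consists of terms of the forms
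\[
H_0^{-1}(\nabla_{t,x}\bA\,\psi),\qquad[m(D),A]\psi,\qquad H_0^{-1}(AA\psi),\qquad A\,H_0^{-1}(A\psi),
\]
with $m$ of order zero. The bound is clear for the first form. For the second it is the usual commutator bound if $\lam\ll N$, and needs no cancellation otherwise. In the last two forms let $\lam$ be the larger frequency of the two potentials. The other potential, summed over its frequencies, is $O(\min(\lam,1))$ in $L^\infty$. If $\lam\ll N$, then $H_0^{-1}$ acts at frequency $\sim N$ and gives the factor $N^{-1}$. If $\lam\gtrsim N$, no further factor is needed.
\end{proof}

\subsection{Time resonance and the near field}
The phase of \eqref{eqZ} is $q_{\theta\theta'}(\eta,\zeta)=|\eta|-\theta\bra{\eta+\zeta}+\theta'\bra\zeta$. It vanishes only for $\eta=0$, as noted in \cite{CL}. We define a linear operator $\cK_\lam$ on matrix functions $W(y,z)$ by setting, for $W=f(y)g(z)^\dagger$,
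\[
\cK_\lam W:=|D|^{-1}P_\lam\bP\,\mathcal F^{-1}_\eta\sum_{\theta,\theta'}\int\frac{\bra{\Pi_{\theta'}(\zeta)\widehat g(\zeta),\al\,\Pi_\theta(\eta+\zeta)\widehat f(\eta+\zeta)}}{q_{\theta\theta'}(\eta,\zeta)}\frac{d\zeta}{(2\pi)^3}.
\]
With $\cL W:=\p_tW+\al^j\p_{y_j}W+(\p_{z_j}W)\al^j+i[\beta,W]$ we then have
\begin{equation}\label{nf}
(\p_t+i|D|)\cK_\lam W=i|D|^{-1}P_\lam\bP\,{\rm tr}(\al W(x,x))+\cK_\lam\cL W .
\end{equation}

\begin{lemma}\label{lem:kernel}
Consider the part of $\cK_\lam$ in which $f$ and $g$ have dyadic frequencies $N\ge M\ge1$, respectively. It has the form $\iint k(p,p')W(x-p,x-p-p')\,dp\,dp'$, where
\[
|k(p,p')|\les\lam^{-2}\bra\lam M^9\,\lam^3\bra{\lam p}^{-4}\bra{p'}^{-5}.
\]
The same holds with the roles of $y$ and $z$ exchanged.
\end{lemma}

\begin{proof}
We claim that for some $\Lambda\gtrsim\min(\lam,1)$ the function $\tilde q=q_{\theta\theta'}/\Lambda$ satisfies $M^{-2}\les|\tilde q|\les1$ and has bounded derivatives in $(\eta/\lam,\zeta/M)$.

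If $N\sim M$ and $\theta=\theta'$, take $\Lambda=\lam$ and write $q=|\eta|-\theta\eta\cdot\frac{\eta+2\zeta}{\bra{\eta+\zeta}+\bra\zeta}$. If $N\sim M$ and $\theta\ne\theta'$, take $\Lambda=M$ and use $|q|\ge\bra\zeta-|\zeta|$. If $N\gg M$, then $\lam\sim N$. For $\theta=-$ take $\Lambda=\lam$. For $\theta=+$ take $\Lambda=M$ and use
\[
|\eta|-\bra{\eta+\zeta}=-\frac{\bra\zeta^2+2\eta\cdot\zeta}{|\eta|+\bra{\eta+\zeta}},\qquad q_{++}=\frac{2(|\eta|\bra\zeta-\eta\cdot\zeta)}{|\eta|+\bra\zeta+\bra{\eta+\zeta}},\qquad|q_{+-}|\ge\bra\zeta-|\zeta|.
\]
This proves the claim, also on a neighborhood of fixed size of the support in the scaled variables.

Since $\tilde q$ does not change sign, Taylor's formula gives $|\nabla\tilde q|\les|\tilde q|^{1/2}$. Hence scaled derivatives of order $j$ of $1/\tilde q$ are $O(M^{2+j})$. The support has volume $O(\lam^3M^3)$. We conclude by integrating by parts four times in $\eta$ and five times in $\zeta$.
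\end{proof}

Let $A^\lo=P_{\le1}A$ and $A^\hi=A-A^\lo$. We put
\[
W_0=\psi(y)\psi(z)^\dagger,\qquad\varpi=1-i(y-z)\cdot\bA^\lo(y),\qquad W=\varpi W_0,
\]
and define the near field, the radiation field and its source by
\[
U^\nr_\lam:=(P_\lam A_0,\cK_\lam W),\qquad Z^\rad_\lam:=Z_\lam-\cK_\lam W,\qquad\fN_\lam:=-\cK_\lam\cL W .
\]
By \eqref{eqZ} and \eqref{nf}, $(\p_t+i|D|)Z_\lam^\rad=\fN_\lam$. Both $Z^\rad_\lam$ and $\fN_\lam$ are divergence free.

\begin{lemma}\label{lem:near}
Let $\varrho:=\sum_MM^{20}|\psi_M|^2$. Then
\begin{equation}\label{near}
|U_\lam^\nr|\les\begin{cases}\lam\bra{\lam\,\cdot}^{-4}*\varrho,&\lam\le1,\\ \lam^{-1}\sum_{M\le N,\ N\gtrsim\lam}M^9L(|\psi_M|,|\psi_N|),&\lam>1.\end{cases}
\end{equation}
Moreover, with averages $L$ that do not depend on $\lam$,
\begin{equation}\label{source}
\|\fN_\lam\|_Y\les\frac{\bra\lam}{\lam^2}\sum_{\substack{\ka,\ M\le N\\ \max(\ka,N)\gtrsim\lam}}\min(\ka,1)\,{\rm med}(\bra\ka,M,N)^{12}\int L(U_\ka^\sharp,h_M^\sharp,h_N^\sharp)\,dx .
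\end{equation}
\end{lemma}

\begin{proof}
Multiplication by $\varpi$ moves frequencies by $O(1)$, and $|\varpi|\les\bra{y-z}$. So \eqref{near} follows from Lemma \ref{lem:kernel}; for $P_\lam A_0$ it is immediate. Next, the Dirac equation gives
\begin{align*}
\cL W={}&i\big(A_0^\lo(y)-A_0^\lo(z)\big)W_0+iW_0\,\al\cdot\big(\bA^\lo(y)-\bA^\lo(z)\big)-i(y-z)_j\,\al^\mu\p_\mu A_j^\lo(y)W_0\\
&+i(\varpi-1)\big(\cA^\lo(y)W_0-W_0\cA^\lo(z)\big)+i\varpi\big(\cA^\hi(y)W_0-W_0\cA^\hi(z)\big).
\end{align*}
Every term contains a difference or a derivative of $A^\lo$, two factors $A^\lo$, or a factor $A^\hi$. Its coefficient is therefore bounded by $\bra{y-z}\sum_\ka\min(\ka,1)$ times an average of translates of $|U_\ka|$. Let the two spinors have frequencies $M\le N$. The lower input frequency of $\cK_\lam$ is then $\les{\rm med}(\bra\ka,M,N)$. Lemma \ref{lem:kernel} costs nine powers of this median. Applying \eqref{bern} to the two factors of lowest frequency costs three more.
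\end{proof}

\section{Linear estimates}\label{sec:lin}

\subsection{A priori assumption}
Let $\cQ_r$ be the family of balls $Q=B(\xi_Q,r)$ with $\xi_Q\in\frac r2\Z^3$. We write $r_Q=r$ and $N_Q=\bra{\xi_Q}$. We call $Q$ \emph{admissible} if $r\le N_Q/20$, and \emph{small} if $r\le1/(100N_Q)$. For admissible $Q$ let $\chi_Q=\chi((D-\xi_Q)/r)$ and $u_Q=\chi_Qu$. Then
\begin{equation}\label{eqQ}
\begin{aligned}
i\p_tu_Q&=\bra Du_Q+\cV[P_{\le r}A]u_Q+f_Q,\\
f_Q&:=\big[\chi_Q,\cV[P_{\le r}A]\big]u+\chi_Q\cV[P_{>r}A]u+\chi_Q\cE .
\end{aligned}
\end{equation}
All time integrals are over $[0,T]$ unless otherwise indicated. We set
\[
c_Q^2:=\|u_Q(0)\|_2^2+2\iint|u_Q||f_Q|\,dx\,dt,\qquad\text{so that}\qquad\|u_Q\|_{L^\infty L^2}\le c_Q .
\]

We may assume $\ve>0$. Let $\ve\le\ve_1\ll1$ and $\mu_0(\zeta)=\ve^{-2}\bra\zeta^{66}(|\widehat{\psi_0}(\zeta)|^2+|\widehat{\psi_0}(-\zeta)|^2)$. Our frequency envelope is
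\[
E(\xi,r):=r^{\frac74}+\int\Big\langle\frac{\zeta-\xi}r\Big\rangle^{-\frac74}\mu_0(\zeta)\,d\zeta,\qquad e(\xi,r)^2:=\ve_1^2\bra\xi^{-66}E(\xi,r),
\]
and $e_Q:=e(\xi_Q,r_Q)$. It is increasing in $r$. By \eqref{small} and the triangle inequality,
\begin{equation}\label{env}
\sum_{r\les1}\frac{E(\xi,r)}r\les1,\qquad E(\xi',r')\les\Big(\frac{r'+|\xi-\xi'|}r\Big)^{\frac74}E(\xi,r)\quad(r'\ge r).
\end{equation}

The a priori assumptions are the following. For all $N$ and $\lam$,
\begin{equation}\label{A1}
N^s\|\psi_N\|_{L^\infty L^2}+N^s\|\psi_N^\flat\|_{L^2L^2}+\lam^{\frac12}\bra\lam^{s+\frac12}\|U_\lam\|_{L^\infty L^2}+\lam^2\bra\lam^{s-1}\|\fN_\lam\|_{L^1Y}\le\ve_1 .
\end{equation}
For all admissible $Q$,
\begin{equation}\label{A2}
c_Q^2\le\ve_1^2N_Q^{1-2s}r_Q^{-1}.
\end{equation}
For all small $Q$ and all $r'\le r_Q$,
\begin{equation}\label{A3}
\sum_{R\in\cQ_{r'},\ R\cap Q\ne\emptyset}c_R^2\le(r_Q/r')^{\frac12}e_Q^2 .
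\end{equation}
They are in force in Sections \ref{sec:lin}, \ref{sec:non}, \ref{sec:energy} and \ref{sec:conc}. By Bernstein's inequality, \eqref{A1} implies the hypothesis of Section \ref{sec:pre}.

Up to a constant, \eqref{A3} extends to every ball $Q=B(\xi,r)$ with $r\bra\xi\les1$, the sum being taken over admissible $R$. Indeed, if $r'\bra\xi\ll1$ we cover $Q$ by $O(1)$ small balls. Otherwise the sum has $O(1)$ terms and \eqref{A2} applies. We shall use \eqref{A3} in this form.

\subsection{Universal tools}
A weight $\Omega>0$ on $\R^n$ is \emph{$\lam$-moderate} if $\Omega(x+p)\les\Omega(x)\bra{\lam p}^{10}$. By Minkowski's inequality, bump multipliers at frequency scales $\gtrsim\lam$ are bounded for the norm $\|\Omega f\|_2$.

\begin{lemma}\label{lem:orth}
Let $\Omega$ be $\lam$-moderate. If the $\lam$-neighborhoods of the Fourier supports of the $f_j$ have bounded overlap, then $\|\Omega\sum f_j\|_2^2\les\sum\|\Omega f_j\|_2^2$. If $r\ge\lam$, then $\sum_{R\in\cQ_r}\|\Omega\chi_Rf\|_2^2\les\|\Omega f\|_2^2$.
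\end{lemma}

\begin{proof}
Take a nonzero Schwartz function $k\ge0$ with Fourier support in the unit ball. Then $\Omega*\lam^nk(\lam\,\cdot)\sim\Omega$, and multiplication by this function enlarges Fourier supports by at most $\lam$. Plancherel's theorem gives the first bound. The second follows by duality, since $1/\Omega$ is also $\lam$-moderate.
\end{proof}

For $F$ on $\R^6$ we define
\[
I_\lam(F):=\lam\iint\bra{\lam(x-y)}^{-2}|F(x,y)|^2dx\,dy,\qquad I_\lam(f,g):=I_\lam(f\otimes g).
\]
Let $\ka\le\lam$. Then
\begin{equation}\label{Imon}
I_\lam(F)\le\frac\lam\ka I_\ka(F).
\end{equation}
If on the Fourier support of $F$ either $D_x$ or $D_x-D_y$ lies in a ball of radius $O(\ka)$, we have the better bound
\begin{equation}\label{Ibern}
I_\lam(F)\les\frac\ka\lam I_\ka(F).
\end{equation}
Indeed, $|F|^2\les\varphi_\ka*|F|^2$ in the corresponding variable, and $\lam^{-1}|\cdot|^{-2}*\varphi_\ka\les\lam^{-1}\ka^2\bra{\ka\,\cdot}^{-2}$.

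\subsection{Transport estimates}

\begin{lemma}\label{lem:transport}
Let $Q\in\cQ_r$ be admissible. Let $b$ be real, bounded and Lipschitz, with $|b(t,x+p)-b(t,x)|\le b^*(t,x)|p|\bra{rp}^2$. Then
\[
\Big|\frac d{dt}\int b|u_Q|^2-\int(\p_tb+v(\xi_Q)\cdot\nabla b)|u_Q|^2\Big|\les\frac r{N_Q}\int b^*|u_Q|^2+\|b\|_\infty\int|u_Q||f_Q| .
\]
\end{lemma}

\begin{proof}
Only frequencies in $B(\xi_Q,4r)$ occur in the first line of \eqref{eqQ}. Let $k_1$ and $k_2$ be the products of $\chi((\zeta-\xi_Q)/4r)$ with
\[
v(\zeta)-v(\xi_Q)\qquad\text{and}\qquad\bra\zeta-\bra{\xi_Q}-v(\xi_Q)\cdot(\zeta-\xi_Q).
\]
They are bumps at scale $r$, of heights $r/N_Q$ and $r^2/N_Q$. The operator acting on $u_Q$ is the sum of $v(\xi_Q)\cdot D$, a Hermitian multiplication operator, and
\[
K=k_2(D)-\tfrac12\sigma\big(P_{\le r}\bA\cdot k_1(D)+k_1(D)\cdot P_{\le r}\bA\big).
\]
Since $\|P_{\le r}\bA\|_\infty\les r$, the symmetric operator $K$ has kernel $O(r^2N_Q^{-1}\varphi_r(x-y))$. Hence $|\bra{u_Q,[K,b]u_Q}_{L^2}|\les rN_Q^{-1}\int b^*|u_Q|^2$, and the lemma follows.
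\end{proof}

If $z(t,x)$ is $1$-Lipschitz in $x$ and $\lam\le r$, the lemma applies to $b=\arctan(\lam z)$ with $b^*\sim\lam\bra{\lam z}^{-2}$. We use this in two ways.

First let $rN_Q\le c$, $z=t-t'-|x-y|$ and $n=(x-y)/|x-y|$. Then $1-v(\xi_Q)\cdot n\ge\frac12N_Q^{-2}$ dominates the error $r/N_Q$. We obtain the flux bound
\begin{equation}\label{flux}
\iint\lam\bra{\lam(t-t'-|x-y|)}^{-2}\big(1-v(\xi_Q)\cdot n\big)|u_Q|^2\,dx\,dt\les c_Q^2\qquad(\lam\les r).
\end{equation}

Second, we call a pair $(R,R')$ of admissible balls \emph{separated} if, for a large constant $C_1$,
\[
\de_{RR'}:=|v(\xi_R)-v(\xi_{R'})|\ge C_1\big(r_R/N_R+r_{R'}/N_{R'}\big).
\]
Let $z$ be the component of $x-y$ in the direction of $v(\xi_R)-v(\xi_{R'})$. We apply the lemma in $x$ and in $y$ to $\iint\arctan(\lam z)|u_R(x)|^2|u_{R'}(y)|^2$. The errors containing $b^*$ are at most a quarter of the main term. Therefore
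\begin{equation}\label{mor}
\int I_\lam(u_R,u_{R'})\,dt\les\de_{RR'}^{-1}c_R^2c_{R'}^2\qquad(\lam\le\min(r_R,r_{R'})).
\end{equation}
The same bound holds for any translate of $u_{R'}$.

\subsection{Estimates for the radiation field}
By \eqref{near} and \eqref{bern},
\begin{equation}\label{nearY}
\|U^\nr_\lam(t)\|_Y\les\ve_1^2\lam^{-2}\bra\lam^{1-s}.
\end{equation}
Hence, by \eqref{small} and \eqref{A1}, the space-time measure
\[
\fm_\lam:=\lam^2\bra\lam^{s-1}\Big[\big(|Z^\rad_\lam(0)|+Z^\rad_\lam(0)^\sharp\big)\de_{t=0}+\big(|\fN_\lam|+\fN_\lam^\sharp\big)\mathbf 1_{[0,T]}(t)\Big]
\]
has mass $O(\ve_1)$. We put
\[
\omega_\lam(t,x):=\mathbf 1_{t\ge0}\,\lam\bra{\lam t}^{-1}\bra{\lam(t-|x|)}^{-3},\qquad\Theta^\xi_\lam(x):=\frac{|v(\xi)\times x|}{|x|}+\frac1{\bra{\lam x}}+\frac1{\bra\xi}.
\]
Both are $\lam$-moderate in $x$.

\begin{lemma}\label{lem:rad}
With space-time convolutions, for $\lam\le1$ we have
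\[
|Z_\lam^\rad|\les\omega_\lam*\fm_\lam,\qquad|v(\xi)\cdot Z_\lam^\rad|\les(\Theta^\xi_\lam\omega_\lam)*\fm_\lam .
\]
For $\lam>1$ we have
\[
|Z^\rad_\lam|\les\lam^{2-s}\omega_1*\fm_\lam,\qquad(Z^\rad_\lam)^\sharp\les\lam^{-s-1}\big(\min(\bra t,\lam)\,\omega_1\big)*\fm_\lam .
\]
\end{lemma}

\begin{proof}
Let $\widetilde P_\lam$ be an enlarged projection, and let $F(t,|x|)$ be the kernel of $e^{-it|D|}|D|^{-2}\widetilde P_\lam$. The standard bound is $|\nabla^jF|\les_{j,k}\lam^{1+j}\bra{\lam t}^{-1}\bra{\lam(t-|x|)}^{-k}$. With $n=x/|x|$, the kernel of $e^{-it|D|}\widetilde P_\lam\bP$ is
\[
(\nabla\otimes\nabla-\Delta)F=-F''(I-n\otimes n)-|x|^{-1}F'(I+n\otimes n).
\]
The first three bounds now follow from Duhamel's formula. For the last one, we decompose the source into pieces supported in unit balls. The norm of the propagator from $L^2(B(y,1))$ to $L^2(B(x,1))$ is $O(1)$. It is also bounded by the integral of the modulus of the kernel over $B(x-y,2)$. This integral is $O(\lam/\bra t)$, and it is $O(\omega_1(t,x-y))$ if $|t-|x-y||>4$.
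\end{proof}

\section{Nonlinear estimates}\label{sec:non}

\subsection{Bilinear estimates for Dirac part}
We introduce
\begin{gather*}
G_\lam(f,g):=\sup_{p}\int I_\lam(f,g(\cdot+p))\,dt,\qquad\Gamma_\lam(f):=G_\lam(f,\sqrt\varrho),\\
\Phi_\lam(f):=\sup_{t',y}\iint\lam\bra{\lam(t-t'-|x-y|)}^{-2}|f|^2\,dx\,dt .
\end{gather*}
We define $\Phi_\lam^\xi$ like $\Phi_\lam$, with the additional factor $\Theta_\lam^\xi(x-y)^2$ in the integral.

\begin{lemma}\label{lem:whitney}
For every small $Q$ and every $M$ there is a family $\cW$ of separated pairs such that, for all $0<\lam\le1$,
\begin{gather}
I_\lam(u_Q,u_M)\les M^2\sum_{(R,R')\in\cW}I_{\min(\lam,r_R,r_{R'})}(u_R,u_{R'}),\label{W1}\\
M^2\sum_{(R,R')\in\cW}\de_{RR'}^{-1}c_R^2c_{R'}^2\les\ve_1^2M^{-53}e_Q^2 .\label{W2}
\end{gather}
The bound \eqref{W1} also holds if $u_M$ and the $u_{R'}$ are translated by a common vector.
\end{lemma}

\begin{proof}
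Write $\xi,r,N$ for $\xi_Q,r_Q,N_Q$. By \eqref{Ibern} we may assume $\lam\le r$.

\emph{Case 1: $M\ll N$ or $M\gg N$.} Let $m=\min(M,N)$. The speeds $|v|$ on the two supports differ by $\gtrsim m^{-2}$. Cover the support of $\widehat{u_Q}$ by $O(1)$ balls $R$ of radius $\sim cr$, and that of $\widehat{u_M}$ by $O(m^6)$ balls $R'$ of radius $\sim cM/m^2$. All these pairs are separated, and Lemma \ref{lem:orth} gives \eqref{W1}. By \eqref{A2} and \eqref{A3}, the left side of \eqref{W2} is $\les\ve_1^2m^{10}M^{2-2s}e_Q^2$.

\emph{Case 2: $M\sim N$.} Let $F=u_Q\otimes u_M$, and let $F_\ka$ be its Littlewood-Paley piece with $|D_x-D_y|\sim\ka$. Here $\ka\les N$. We use Lemma \ref{lem:orth} for $\ka\ge\lam$, and \eqref{Ibern} with the Cauchy-Schwarz inequality for $\ka<\lam$. Choosing dyadic $r'\sim c\ka/N^2$ and applying \eqref{Imon}, we get
\[
I_\lam(F)\les\sum_\ka I_{\min(\lam,\ka)}(F_\ka)\les N^2\sum_\ka I_{\min(\lam,r')}(F_\ka).
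\]
We decompose the second factor of $F_\ka$ by a smooth partition of unity into balls $R'\in\cQ_{r'}$. If $r'<r$ we also decompose the first factor into balls $R\in\cQ_{r'}$, and otherwise we take $R=Q$. Only pairs with $|\xi_R-\xi_{R'}|\sim\ka$ occur. They are separated, because $\de_{RR'}\gtrsim\ka N^{-3}\sim r'/(cN)$. Lemma \ref{lem:orth} gives \eqref{W1}.

For fixed $r'$, each $R$ has $O(N^6)$ partners $R'$. By \eqref{A3} and \eqref{env} they satisfy $c_{R'}^2\les\ve_1^2N^{-62}E(\xi_R,r')$. So the left side of \eqref{W2} is at most a constant times
\[
\ve_1^2N^{-53}\Big(c_Q^2\sum_{r\le r'\les1}\frac{E(\xi,r')}{r'}+\sum_{r'<r}\frac1{r'}\sum_Rc_R^2E(\xi_R,r')\Big).
\]
The first term in parentheses is $O(e_Q^2)$. In the second, we split $E(\xi_R,r')$ into the integral over $|\zeta-\xi|\le10r$ and a remainder. The remainder is $O((r'/r)^{7/4}E(\xi,r))$, so by \eqref{A3} and \eqref{env} it contributes
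\[
\les\sum_{r'<r}(r'/r)^{\frac14}\,\frac{E(\xi,r)}r\,e_Q^2\les e_Q^2 .
\]
For fixed $\zeta$ with $|\zeta-\xi|\le10r$, we group the balls $R$ according to $r'+|\xi_R-\zeta|\sim\ell$. Then
\[
\sum_{r'<r}\frac1{r'}\sum_Rc_R^2\Big\langle\frac{\zeta-\xi_R}{r'}\Big\rangle^{-\frac74}\les\sum_{r'\le\ell\les r}\Big(\frac{r'}\ell\Big)^{\frac14}\frac{e(\zeta,\ell)^2}\ell\les\ve_1^2N^{-66}.
\]
Since $\int_{|\zeta-\xi|\le10r}\mu_0\les E(\xi,r)$, this part is $O(e_Q^2)$ as well.
\end{proof}

\begin{lemma}\label{lem:bil}
Let $\lam\le1$. For $M\le N$,
\begin{equation}\label{bil1}
G_\lam(h_M,h_N)\les\ve_1^4M^{47}(MN)^{-2s},\qquad\Gamma_\lam(h_N)\les\ve_1^4N^{-2s},\qquad\Phi_\lam(h_N)\les\ve_1^2N^{12-2s}.
\end{equation}
If $w=m(D)u$, where $m$ is a bump adapted to $B(\xi,r)$ and $r\bra\xi\les1$, then
\begin{equation}\label{bil2}
\|w\|_{L^\infty L^2}^2+\ve_1^{-2}\Gamma_\lam(w)\les e(\xi,r)^2,\qquad\text{and}\qquad\Phi^\xi_\lam(w)\les e(\xi,r)^2\ \text{ if }\lam\les r .
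\end{equation}
\end{lemma}

\begin{proof}
We have $|\psi_N|\les|u_N|+|\psi^\flat_N|$. All terms containing $\psi^\flat$ are bounded by means of its $L^2L^2$ norm in \eqref{A1}, because the weights are bounded. So we may replace $\psi$ by $u$.

By Lemma \ref{lem:whitney} and \eqref{mor}, $G_\lam(u_Q,u_M)\les\ve_1^2M^{-53}e_Q^2$ for small $Q$. Covering the support of $m$ by $O(1)$ balls $Q$ of radius $\sim cr$, we get the first part of \eqref{bil2}. For these balls, $\Theta_\lam^\xi(x)^2\les1-v(\xi_Q)\cdot x/|x|+\bra{\lam x}^{-2}$. The second part thus follows from \eqref{flux} and $\bra{\lam x}\bra{\lam(t-|x|)}\gtrsim\bra{\lam t}$.

For \eqref{bil1} we cover the supports by balls and apply \eqref{Imon} and Lemma \ref{lem:orth}. If $M\sim N$, we use $O(N^6)$ balls of radius $\sim c/N$. They have $e_Q^2\les\ve_1^2N^{-67}$, and so $G_\lam(u_N,u_M)\les\ve_1^4N^{1+6-53-67}=\ve_1^4N^{47-4s}$. The same covering, with \eqref{flux} and \eqref{A2}, gives $\Phi_\lam(u_N)\les\ve_1^2N^{1+6+2+2-2s}$. If $M\ll N$, we use $O(M^6)$ balls of radius $\sim c/M$ for $u_M$ and $O(M^6)$ balls of radius $\sim cN/M^2$ for $u_N$. The pairs are separated, with $\de_{RR'}\gtrsim M^{-2}$. Then \eqref{mor} and \eqref{A2} give $G_\lam(u_M,u_N)\les\ve_1^4M^{19}(MN)^{-2s}$. Finally, the bound on $\Gamma_\lam(h_N)$ follows by summation, since $20+47<2s$.
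\end{proof}

In particular, uniformly in $p$,
\begin{equation}\label{bil3}
\|h_M^\sharp(\cdot+p)\,h_N^\sharp\|_{L^2L^2}\les\ve_1^2\min(M,N)^{24}(MN)^{-s}.
\end{equation}

\subsection{Trilinear estimates with Maxwell part}

\begin{lemma}\label{lem:tri}
For all $\lam$ and $M\le N$,
\[
\iint L(U_\lam^\sharp,h_M^\sharp,h_N^\sharp)\,dx\,dt\les\ve_1^3\bra\lam^{-s-\frac13}(MN)^{-s}\min\big(M^{24},\bra\lam^{24}M^{\frac12}\big).
\]
\end{lemma}

\begin{proof}
For $\lam\le1$ the near field contributes $\les\Gamma_\lam(h_M)^{1/2}\Gamma_\lam(h_N)^{1/2}$, which is acceptable by \eqref{bil1}. For $\lam>1$, \eqref{near} and \eqref{bern} give
\[
(U_\lam^\nr)^\sharp\les\lam^{-1}\sum_{M'\le N',\ N'\gtrsim\lam}M'^{11}L(h_{M'}^\sharp,h_{N'}^\sharp).
\]
We apply \eqref{bil3} to the pairs $(M',N)$ and $(N',M)$. The sum over $M'$ converges since $11+24<s$. The result is $\ve_1^4\lam^{-s-1}\min(\lam,M)^{24}(MN)^{-s}$.

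For the radiation field we use Lemma \ref{lem:rad} and put $h_N$ in $L^\infty L^2$. Let $\ka\le1$. For every space-time translate of $\omega_\ka$,
\[
\|\omega_\ka h_M\|_{L^1L^2}\les\log(2M)\|h_M\|_{L^\infty L^2}+M^{-6}\Phi_\ka(h_M)^{\frac12}\les\ve_1M^{\frac12-s},
\]
as one sees by splitting the time integral at $\ka t=M^{12}$. This settles $\lam\le1$, and gives the second bound for $\lam>1$. For the first bound we use $\min(\bra t,\lam)\le\lam^{2/3}\bra t^{1/3}$ and $\|\bra t^{1/3}\omega_1h_M\|_{L^1L^2}\les\Phi_1(h_M)^{1/2}$.
\end{proof}

We also need a gain when a product is tested on a small frequency ball. Let $r'\le r\le1$. We say that a family of seminorms $\fB_t$ has \emph{type $(r,r',w)$} if
\begin{equation}\label{type}
\fB_t(f)\les\|\bra{\ka(\cdot-y)}^{-1}w(t)\|_2\,\|\bra{\ka(\cdot-y)}\,\varphi_r*|f|\|_2\qquad(y\in\R^3,\ 0\le\ka\le r').
\end{equation}
We write $\fB(f)=\int\fB_t(f(t))\,dt$.

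\begin{lemma}\label{lem:test}
Let $\fB_t$ have type $(r,r',w)$, and let $\lam\le1$ in {\rm(i)} and {\rm(ii)}.
\begin{itemize}
\item[(i)] If $|f|\le(\lam\bra{\lam\,\cdot}^{-4}*\varrho)|g|$ and $\ka=\min(\lam,r')$, then
\[
\fB_t(f)\les(\lam/\ka)^{\frac12}\min(1,r/\lam)^{\frac32}I_\ka(w,\sqrt\varrho)^{\frac12}I_\lam(g,\sqrt\varrho)^{\frac12}.
\]
\item[(ii)] If $|f|\le(\omega_\lam*\fm)|g|$ and $\fm$ has mass $O(\ve_1)$, then
\[
\fB(f)\les\ve_1\min(1,r/\lam)\|w\|_{L^\infty L^2}\Phi_\lam(g)^{\frac12},\qquad\|f\|_{L^1L^2}\les\ve_1\Phi_\lam(g)^{\frac12}.
\]
The same holds with $\Theta_\lam^\xi\omega_\lam$ and $\Phi_\lam^\xi$ in place of $\omega_\lam$ and $\Phi_\lam$.
\item[(iii)] If $|f|\les\sum_{\max(\lam,M)\gtrsim N}N\lam\,L(|U_\lam|,|h_M|)$, then
\[
\fB(f)\les\ve_1^2N^{-33}r^{\frac78}(r/r')^{\frac12}\Big(\|w\|_{L^\infty L^2}+\sup_{\ka\le1}\Gamma_\ka(w)^{\frac12}\Big).
\]
\end{itemize}
\end{lemma}

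\begin{proof}
(i) Write $f=\int f^y\varrho(y)\,dy$ with $|f^y|\le\lam\bra{\lam(\cdot-y)}^{-4}|g|$. Young's inequality, from $L^2$ or from $L^1$ into $L^2$, gives
\[
\|\bra{\ka(\cdot-y)}\varphi_r*|f^y|\|_2\les\lam\min(1,r/\lam)^{\frac32}\|\bra{\lam(\cdot-y)}^{-1}g\|_2 .
\]
Now use \eqref{type} and the Cauchy-Schwarz inequality in $y$.

(ii) It suffices to treat a single shell, say with vertex at the origin. Let $\Omega=\bra{\lam(t-|x|)}^{-1}$. By the Cauchy-Schwarz inequality,
\[
\|\varphi_r*(\Omega^3|g|)\|_2^2\les\|\varphi_r*\Omega^4\|_\infty\|\Omega g\|_2^2\les\min\Big(1,\frac r\lam,\frac{r^3}{\lam^3}\bra{\lam t}^2\Big)\|\Omega g\|_2^2 .
\]
The integral of this minimum against $\lam\bra{\lam t}^{-2}dt$ is $O(\min(1,r/\lam)^2)$. We conclude by \eqref{type} with $\ka=0$ and the Cauchy-Schwarz inequality in $t$. The second bound uses only the last step. For the variant, replace $g$ by $\Theta_\lam^\xi g$.

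(iii) For $\lam\le1$ we have $M\gtrsim N$, and we use (i), (ii) and \eqref{bil1}. The factor in (i) is at most $(r/r')^{1/2}\min(1,r/\lam)$. Moreover,
\[
\sum_{\lam\le1}\sum_{M\gtrsim N}N\lam\min(1,r/\lam)M^{6-s}\les N^{-33}r^{7/8}.
\]
For $\lam>1$, the radiation field is handled by (ii) with $\omega_1$. This gives the factor $r\sum N\lam^{3-s}M^{6-s}\les rN^{-33}$.

It remains to treat the near field for $\lam>1$. By \eqref{near} and $M'^9|\psi_{M'}|\le\sqrt\varrho/M'$, its contribution is bounded by a superposition of products $\sqrt\varrho(\cdot+p)H$. Here each $H$ is $N$ times a product of translates of $|\psi_{N'}|$ and $|h_M|$, with $N'\gtrsim\lam$. By \eqref{bern} and \eqref{bil3}, the norms $\|H\|_{L^2L^2}$ add up to $O(\ve_1^2N^{1-s})$. We decompose each product into pieces supported in unit balls $B(y,1)$ and use \eqref{type} with $\ka=r'$. Taking $p=0$ for simplicity, we get the bound
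\[
r^{\frac32}\iint\|\bra{r'(\cdot-y)}^{-1}w\|_2(\sqrt\varrho)^\sharp(y)H^\sharp(y)\,dy\,dt\les r(r/r')^{\frac12}\Gamma_{r'}(w)^{\frac12}\|H\|_{L^2L^2}.\qedhere
\]
\end{proof}

\section{Proof of main theorem}\label{sec:main}

Functions in $\dot H^1\cap\dot H^s$ are multipliers of $H^s$. Hence a contraction argument gives a unique local solution of \eqref{maineq}, which continues as long as $(\psi,\nabla_{t,x}\bA)$ is bounded in $H^s\times H^{s-1}$. The following two propositions improve the a priori assumptions.

\begin{prop}[Energy estimates]\label{prop:energy}
Assume \eqref{A1}--\eqref{A3}. Then \eqref{A1} and \eqref{A2} hold with $C(\ve+\ve_1^{3/2})$ in place of $\ve_1$. Moreover,
\begin{equation}\label{tail}
\|\psi_N\|_{L^\infty L^2}^2\les\sum_{N'\sim N}\|\psi_{N'}(0)\|_2^2+\ve_1^3N^{-2s-\frac13}.
\end{equation}
\end{prop}

\begin{prop}[Concentration estimates]\label{prop:conc}
Assume \eqref{A1}--\eqref{A3}. Then \eqref{A3} holds with $C(\ve+\ve_1^{3/2})$ in place of $\ve_1$.
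\end{prop}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\ve_1(T)$ be the least constant for which \eqref{A1}--\eqref{A3} hold on $[0,T]$. We first check that it is finite and continuous while the solution exists. For this purpose, constants may depend on the solution on a compact time interval.

By \eqref{eqZ} and the equation for $A_0$, the functions $\lam^{1/2}\bra\lam^{s+1/2}\|U_\lam(t)\|_2$ are bounded and equicontinuous. Lemmas \ref{lem:u} and \ref{lem:near} then give, at each time,
\[
\|\fN_\lam\|_Y\les\lam^{-2}\bra\lam^{1-s},\qquad\|\psi^\flat_N\|_2\les N^{-s},\qquad\|f_Q\|_2\les N_Q^{-s}.
\]
For small $Q\in\cQ_r$ and $R$ as in \eqref{A3}, we also have $(\sum_R\|f_R\|_2^2)^{1/2}\les rN_Q^{-s}$. Indeed, the commutators are bounded using $\|P_{\le r'}A\|_\infty\les r$. The other terms are bounded, by Bernstein's inequality, by
\begin{equation}\label{fixed}
\sum_{\max(\lam,M)\gtrsim N_Q}\bra\lam\min(\lam,r)^{\frac32}\|U_\lam\|_2\|h_M\|_2\les rN_Q^{-s}.
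\end{equation}
So $(\sum_Rc_R^2)^{1/2}$ is Lipschitz in $T$ with constant $O(rN_Q^{-s})$, while $E(\xi_Q,r)\ge r^{7/4}$. All normalized quantities in \eqref{A1}--\eqref{A3} are therefore equicontinuous in $T$.

At $t=0$ the sum \eqref{fixed} is $O(\ve^2rN_Q^{-s})$, and it controls the contribution of $\psi^\flat$ to $u$ on $B(\xi_Q,4r)$. By the definition of $E$ we get, with absolute constants,
\begin{equation}\label{init}
\sum_R\|u_R(0)\|_2^2\les\ve^2N_Q^{-66}E(\xi_Q,r),\qquad\ve_1(0)\les\ve .
\end{equation}

The two propositions and continuity now give $\ve_1(T)\les\ve$ for all $T$. By \eqref{tail} and \eqref{A1} the solution is global and obeys the Sobolev bounds in (i). The $L^4$ bound follows from \eqref{bil3} and \eqref{bern}. Since $\|\psi(t)\|_4$ is Lipschitz, it tends to zero. Interpolation and $\|\psi^\flat\|_2\les\|\bA\|_6\|\psi\|_3$ yield
\begin{equation}\label{disp}
\|\psi(t)\|_p\to0\quad(2<p\le\infty),\qquad\|\psi^\flat(t)\|_2\to0,\qquad\|u(t)\|_2\to\|\psi_0\|_2 .
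\end{equation}
The remaining assertions are proved in Sections \ref{sec:dirac} and \ref{sec:maxwell}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
We use \cite[Theorem 1.1]{CS}. For $\omega>-1$ close to $-1$ and $\de=\sqrt{1-\omega^2}$, it provides a nonzero solution of
\[
(H_0-\omega)\phi=\cA\phi,\qquad A_\mu=(-\Delta)^{-1}\bra{\phi,\al_\mu\phi}.
\]
This solution has the form $\phi(x)=\de^2\Psi_\de(\de x)$, with $\Psi_\de$ bounded in $H^2$ as $\de\to0$. Its current is divergence free, so it is in the Coulomb gauge.

We have $\|\phi\|_{H^2}\les\de^{1/2}$. For $k\ge2$ the equation gives $\|\phi\|_{H^{k+1}}\les\|\phi\|_{H^k}+\|\phi\|_{H^k}^3$. Thus $\phi\to0$ in every $H^k$, and $\|(\bA,0)\|_{\bf M}\les\|\phi\|_{H^{40}}^2\to0$. Next, $\|A\|_6\les\|\phi\|_{12/5}^2\les\de^{3/2}$ and $\phi=(H_0+\omega)(\de^2-\Delta)^{-1}\cA\phi$. Separating low and high frequencies, we find
\[
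\|\phi\|_{W^{40,3/2}}\les\de^{-2}\|A\|_6\|\phi\|_2+\|A\|_{W^{40,6}}\|\phi\|_{H^{40}}\les1 .
\]
So $\|\phi\|_{\bf D}\les1$ by \eqref{embed}. The remaining limits follow by interpolation with the $H^k$ norms.
\end{proof}

\section{Proof of energy estimates}\label{sec:energy}

\subsection{The bounds on Dirac part}
Let $Q\in\cQ_r$ be admissible and $N\sim N_Q$. By \eqref{eqQ} and \eqref{errE},
\[
|f_Q|\les\sum_{\max(\lam,M)\gtrsim N}\frac\lam rL(|U_\lam|,|h_M|).
\]
We apply \eqref{bern} to the factor of lowest frequency in $|u_Q||f_Q|$, and then Lemma \ref{lem:tri}. We use its second bound if $M\gtrsim N$ and its first bound if $M\ll N$. This gives
\begin{align*}
\iint|u_Q||f_Q|&\les\frac{\ve_1^3}r\Big(\sum_{\lam,\ M\gtrsim N}\lam\bra\lam^{26-s}N^{\frac12}(MN)^{-s}+\sum_{\lam\gtrsim N\gg M}\lam^{\frac23-s}M^{26-s}N^{-s}\Big)\\
&\les\ve_1^3\,\frac Nr\,N^{-2s-\frac13}.
\end{align*}
This improves \eqref{A2}. Taking $r\sim N$ and using $\|\psi^\flat_N\|_2\les\ve_1^2N^{-s-1}$, we obtain \eqref{tail}.

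Next, $\|U_\lam^\sharp\|_\infty\les\ve_1\lam\bra\lam^{-s-2}$, and by \eqref{bern},
\[
\big\||U_\lam||\psi_M|\big\|_{L^2L^2}^2\les\min(\bra\lam,M)^3\|U_\lam^\sharp\|_{L^\infty_{t,x}}\iint L(U_\lam^\sharp,h_M^\sharp,h_M^\sharp).
\]
By Lemma \ref{lem:tri}, this is $\les\ve_1^4\lam\bra\lam^{25-2s}M^{\frac12-2s}$ if $M\ge\bra\lam$, and $\les\ve_1^4\lam\bra\lam^{-2s-2}M^{27-2s}$ otherwise. Summing the square roots over $\max(\lam,M)\gtrsim N$ gives $\|\psi_N^\flat\|_{L^2L^2}\les\ve_1^2N^{-s-3/4}$.

\subsection{The bounds on Maxwell part}
We insert the first bound of Lemma \ref{lem:tri} into \eqref{source}. The total loss is at most the $36$th power of the median frequency, and $36<s$. Hence $\|\fN_\lam\|_{L^1Y}\les\ve_1^3\lam^{-2}\bra\lam^{1-s}$. For $\lam\le1$ the sum in \eqref{source} does not depend on $\lam$, so we have also proved
\begin{equation}\label{unif}
\int\sup_{\lam\le1}\lam^2\|\fN_\lam(t)\|_Y\,dt\les\ve_1^3 .
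\end{equation}
Functions of frequency $\lam$ satisfy $\|f\|_2\les\min(\lam,1)^{3/2}\|f\|_Y$. Duhamel's formula for $Z^\rad_\lam$ and \eqref{nearY} therefore give $\|U_\lam\|_2\les(\ve+\ve_1^2)\lam^{-1/2}\bra\lam^{-s-1/2}$. This completes the proof of Proposition \ref{prop:energy}.

\section{Proof of concentration estimates}\label{sec:conc}

Fix a small ball $Q=B(\xi,r)$ and $r'\le r$, and let $N=\bra\xi$. The sums below are over the $R\in\cQ_{r'}$ that meet $Q$. In view of \eqref{init}, Proposition \ref{prop:conc} follows from
\begin{equation}\label{goal}
\sum_R\iint|u_R||f_R|\les\ve_1(r/r')^{\frac12}e_Q^2 .
\end{equation}
The constant has to be independent of $N$. The factor $\Theta_\lam^\xi$ is what makes this possible.

Let $w=\chi((D-\xi)/4r)u$. By Lemma \ref{lem:orth}, $\fB_t(f)=\sum_R\int|u_R||\chi_Rf|\,dx$ has type $(r,r',w)$. After projection to frequencies $\sim N$, the terms $\cE$ and $\sum_{\lam>1/N}\cV[P_\lam A]u$ satisfy the hypothesis of Lemma \ref{lem:test}(iii). By \eqref{bil2} their contribution is
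\[
\les\ve_1^2N^{-33}r^{\frac78}(r/r')^{\frac12}e_Q\le\ve_1(r/r')^{\frac12}e_Q^2 .
\]

Now let $\lam\le1/N$ and $\ell=\max(r,\lam)$. Only frequencies $\zeta$ with $|\zeta-\xi|\les\ell$ are involved, and there $v(\zeta)-v(\xi)=O(\ell/N)$. We write $v(D)=v(\xi)+(v(D)-v(\xi))$ in $\cV[P_\lam A]$. Up to bump multipliers acting on the output, the corresponding part of $f_R$ is then a sum of $O(1)$ terms
\[
[\chi_R,b]g\quad(\lam\le r')\qquad\text{or}\qquad\chi_R(bg)\quad(\lam>r').
\]
Here $g=m(D)u$ with $m$ a bump adapted to $B(\xi,C\ell)$, and $b$ is $P_\lam(A_0+v(\xi)\cdot\bA)$ or $N^{-1}P_\lam A_j$. By \eqref{near} and Lemma \ref{lem:rad},
\[
|b|+\lam^{-1}|\nabla b|\les\Omega_1+\Omega_2,\qquad\Omega_1=\lam\bra{\lam\,\cdot}^{-4}*\varrho,\qquad\Omega_2=(\Theta_\lam^\xi\omega_\lam)*\fm_\lam .
\]
The bound on the gradient holds because $b$ has frequency $\lam$ and the weights are $\lam$-moderate.

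\emph{Case 1: $\lam\le r'$.} Let $\widetilde\chi_R=\chi((D-\xi_R)/4r')$. The mean value theorem gives
\[
|[\chi_R,b]g|\les\frac\lam{r'}(\Omega_1+\Omega_2)\,\varphi_{r'}*|\widetilde\chi_Rg| .
\]
By Lemma \ref{lem:orth}, Lemma \ref{lem:test}(ii) and \eqref{bil2}, the contribution to \eqref{goal} is
\[
\les\frac\lam{r'}\Big(\Gamma_\lam(w)^{\frac12}\Gamma_\lam(g)^{\frac12}+\|w\|_{L^\infty L^2}\|\Omega_2g\|_{L^1L^2}\Big)\les\frac\lam{r'}\ve_1e_Q^2 .
\]

\emph{Case 2: $r'<\lam\le r$.} Lemma \ref{lem:test}(i), (ii) and \eqref{bil2} give the bound $(\lam/r')^{1/2}\ve_1e_Q^2$.

\emph{Case 3: $r<\lam\le1/N$.} The same estimates and \eqref{env} give the bound
\[
\ve_1\Big(\frac r{r'}\Big)^{\frac12}\frac r\lam\,e_Q\,e(\xi,\lam)\les\ve_1\Big(\frac r{r'}\Big)^{\frac12}\Big(\frac r\lam\Big)^{\frac18}e_Q^2 .
\]

In each case the sum over $\lam$ is geometric, and \eqref{goal} follows.

\section{Asymptotic behavior for the spinor field}\label{sec:dirac}

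All previous estimates now hold with $T=\infty$. We define the profile $\phi(t)=e^{it\bra D}u(t)$ and fix $\gamma=1/100$. In this section $N_0$ is a large dyadic number, on which constants may depend. We put
\[
w=(P_{\le4N_0}u,\ v(D)P_{\le4N_0}u),\qquad J_\lam(t)=I_\lam\big(w(t),\sqrt{\varrho(t)}\big).
\]

\subsection{A Morawetz estimate with expanding weight}

\begin{lemma}\label{lem:expand}
Let $\lam(t)=\Lambda t^{\gamma-1}$, and let $[t_1,t_2]\subset[T_0,\infty)$ be an interval on which $t^{\gamma/2-1}\le\lam(t)\le1$. Then $\int_{t_1}^{t_2}J_{\lam(t)}(t)\,dt\to0$ as $T_0\to\infty$, uniformly in $\Lambda$, $t_1$ and $t_2$.
\end{lemma}

\begin{proof}
The part of $\varrho$ coming from $\psi^\flat$ contributes $\les\sum_MM^{20}\|\psi^\flat_M\|^2_{L^2([T_0,\infty);L^2)}\to0$. For the rest we cover the Fourier support of $w$ by finitely many small balls and use Lemma \ref{lem:whitney}. Fix a separated pair $(R,R')$. Let $\de=\de_{RR'}$, $r_0=\min(r_R,r_{R'})$ and $\ell(t)=1/\min(\lam(t),r_0)$. By \eqref{W2} and dominated convergence, it suffices to show that
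\[
\mathcal I:=\int_{t_1}^{t_2}I_{1/\ell(t)}(u_R,u_{R'})\,dt
\]
is $O(\de^{-1}c_R^2c_{R'}^2)$ and tends to zero uniformly as $T_0\to\infty$.

Let $z$ be as in the proof of \eqref{mor}, and let $d\pi_t=|u_R(x)|^2|u_{R'}(y)|^2dx\,dy$. We apply Lemma \ref{lem:transport} with $b=\arctan(z/\ell)$. Since $0\le\ell'/\ell\le1/t$, the new term $\p_tb$ is absorbed by the main term where $z\le\de t/4$. Elsewhere it is $O(\ell/(\de t^2))$. Thus
\begin{equation}\label{exp1}
\de\,\mathcal I\les\int\Big(\frac\pi2-\arctan\frac z{\ell(t_1)}\Big)d\pi_{t_1}+\mathcal S(t_1)+c_R^2c_{R'}^2\int_{t_1}^{t_2}\frac{dt}{\lam(t)\de t^2},
\end{equation}
where $\mathcal S(t)=\int_t^\infty\!\int(c_{R'}^2|u_R||f_R|+c_R^2|u_{R'}||f_{R'}|)$. Note that $\mathcal S(t)\le c_R^2c_{R'}^2$ and $\mathcal S(t)\to0$.

Define $t_*$ by $\Lambda\de t_*^\gamma=1$. For $t\le t_*$ we use the trivial bound $I_{1/\ell}\le\lam(t)c_R^2c_{R'}^2$, and for $t\ge t_*$ we use \eqref{exp1}. Both give $O(\de^{-1}c_R^2c_{R'}^2)$.

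For the convergence, note that $1/\lam(t)\le t^{1-\gamma/2}$. By \eqref{exp1} it is then enough to show that $\pi_t(z\le\de t/4)\to0$. Let $b_0=\frac\pi2-\arctan(r_0(z-\de t/2+z_0))$. Lemma \ref{lem:transport} gives
\[
\int b_0(t)\,d\pi_t\le\int b_0(t')\,d\pi_{t'}+C\mathcal S(t')\qquad(t\ge t').
\]
The right side is as small as we wish if we take first $t'$ and then $z_0$ large. For large $t$ we have $b_0(t)\ge\pi/2$ on $\{z\le\de t/4\}$, which proves the claim.
\end{proof}

\subsection{Localization of the profile}
Let $m\in C_0^\infty$ and $t\ge1$. By stationary phase, the kernel of $m(D)e^{-it\bra D}$ is
\begin{equation}\label{stat}
t^{-\frac32}e^{-i\sqrt{t^2-|x|^2}}k(t,x/t)+O\big((t+|x|)^{-\infty}\big).
\end{equation}
Here $k(t,\cdot)$ is bounded in $C^\infty$ and supported in a fixed ball of radius less than one. Moreover $k(t,V)=k_0(V)m(v^{-1}(V))+O(1/t)$, where $k_0$ is a constant multiple of $(1-|V|^2)^{-5/4}$.

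For $t\ge T_0\ge1$ we set $d(t)=(T_0/t)^{1-\gamma}$, $X(t)=4td(t)$ and
\[
\cP(t):=e^{-it\bra D}P_{\le N_0}\,\chi(x/X(t))\,P_{\le N_0}e^{it\bra D}.
\]

\begin{lemma}\label{lem:P}
The kernels of $\cP$ and of $X[v(D),\cP]$ are $O(d^3\bra{d(x-y)}^{-j})$ for every $j$.
\end{lemma}

\begin{proof}
We insert \eqref{stat}. Up to negligible terms, $\cP(x,y)$ is $t^{-3}$ times an integral over $|z|\le2X\le8t$ with phase
\[
\sqrt{t^2-|y-z|^2}-\sqrt{t^2-|x-z|^2}.
\]
By strict concavity, the gradient of this phase is $\gtrsim|x-y|/t$. Its derivatives of order $n$ are $O(|x-y|t^{-n})$. We rescale $z$ by $X$ and integrate by parts.

In the commutator we may replace $v$ by a compactly supported multiplier, which is an average of translations by $p$ against a Schwartz function. The argument then applies with $X(\chi((z-p)/X)-\chi(z/X))$ in place of $\chi(z/X)$, and the constants grow polynomially in $p$.
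\end{proof}

\begin{prop}\label{prop:tight}
For every $\eta>0$ there are $N_0$ and $T_0$ such that $\|u(t)-\cP(t)u(t)\|_2\le\eta$ for all $t\ge T_0$.
\end{prop}

\begin{proof}
Since $0\le\cP\le1$, we have $\|u-\cP u\|_2^2\le\|u\|_2^2-\bra{u,\cP u}$, where brackets now denote the $L^2$ product. Fix $N_0$ so that $\|u\|_2^2-\|P_{\le N_0}u\|_2^2\le\eta^2/2$ for all times. By finite speed of propagation, the charge of $\psi(t)$ in $\{|x|\ge2t\}$ tends to zero. With \eqref{stat} and \eqref{disp}, this shows that $\|P_{\le N_0}u\|_2^2-\bra{u,\cP u}$, evaluated at $t=T_0$, tends to zero as $T_0\to\infty$.

Since $\p_t\chi(x/X)\ge0$,
\begin{equation}\label{heis}
\frac d{dt}\bra{u,\cP u}\ge-2\big|\bra{\cP u,\cV[A^\hi]u+\cE}\big|-\sum_{\lam\le1}\big|\bra{u,[\cV[P_\lam A],\cP]u}\big| .
\end{equation}
By \eqref{disp}, it remains to show that the integral of the right side over $[T_0,\infty)$ tends to zero as $T_0\to\infty$. We divide time into blocks $[T,2T]$ with $T=2^nT_0$.

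\emph{The first term.} It is $\les\int|w|\,\varphi_d*|f|$, where $f=P_{\le4N_0}(\cV[A^\hi]u+\cE)$. This seminorm of $f$ has type $(d,d,w)$. By Lemma \ref{lem:test}(iii), each block contributes $O(d(T)^{7/8})$, and $\int|w|\,\varphi_1*|f|\,dx$ is integrable in time. Hence the times with $d\le\de$ contribute $O(\de^{7/8})$. For fixed $\de$, the times with $d\ge\de$ contribute $o(1)$.

\emph{The commutators.} Let $\Omega_\lam=\lam\bra{\lam\,\cdot}^{-4}*\varrho+\omega_\lam*\fm_\lam$. This is a $\lam$-moderate majorant of $|U_\lam|+\lam^{-1}|\nabla U_\lam|$. By Lemma \ref{lem:P}, the term with index $\lam$ in \eqref{heis} is at most a constant times
\[
\int|w|\,\varphi_d*(\Omega_\lam|w|)\quad(\lam>d),\qquad\Big(\frac\lam d+\frac1X\Big)\int\Omega_\lam|w|^2\quad(\lam\le d).
\]
Since $\Omega_\lam\les\lam$, the frequencies $\lam\le1/t$ contribute $O(1/(tX))$, whose integral is $O(1/T_0)$. For the other frequencies $1/X\le\lam/d$.

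\emph{The near field.} By Lemma \ref{lem:test}(i), the first part of $\Omega_\lam$ contributes
\[
\les\sum_{1/t<\lam\le d}\frac\lam dJ_\lam+\sum_{d<\lam\le1}\frac d\lam(J_d+J_\lam).
\]
If $\lam\le2t^{\gamma/2-1}$, then $\lam/d\les t^{-\gamma/2}$. Since $\int J_\lam\,dt\les1$, these frequencies give $O(T^{-\gamma/2}\log T)$ on each block. The remaining part is bounded by $\sum_{j\in\Z}2^{-|j|}J_{2^jd(t)}(t)$, with each term restricted to the times at which $t^{\gamma/2-1}\le2^jd(t)\le1$. Its integral tends to zero by Lemma \ref{lem:expand}.

\emph{The radiation field.} Consider a block $[T,2T]$. A shell with vertex at a time $t'\le T/2$ satisfies $\|\omega_\lam w\|_{L^1([T,2T];L^2)}\les(\lam T)^{-1/2}\Phi_\lam(w)^{1/2}$. For the later shells we use Lemma \ref{lem:test}(ii), whose bounds are proportional to the mass of the measure. So the block contributes
\begin{align*}
&\les\sum_{\lam\le1}\min\Big(1,\frac\lam d\Big)(\lam T)^{-\frac12}+\sum_{\lam\le1}\min\Big(\frac\lam d,\frac d\lam\Big)\fm_\lam\big([T/2,2T]\times\R^3\big)\\
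&\les X(T)^{-\frac12}+\int_{T/2}^{2T}\sup_{\lam\le1}\lam^2\|\fN_\lam\|_Y\,dt .
\end{align*}
By \eqref{unif}, the sum over the blocks tends to zero as $T_0\to\infty$.
\end{proof}

\subsection{Proof of \eqref{sc-d} and \eqref{sc-x}}\label{sec:conv}
Let $K=t^{-9/10}$ and $A^<=\chi(D/K)A$, and define
\[
B^<(t,\xi)=\int_1^t\big(A_0^<+v(\xi)\cdot\bA^<\big)(t',t'v(\xi))\,dt' .
\]
By \eqref{A1}, $\||\zeta|^k\widehat{A^<}\|_1\les K^{k+1}$ and $\|A-A^<\|_2\les K^{-1/2}$. It follows that $|\nabla_\xi^kB^<|\les t^{k/5}$ for $k\ge1$. Also
\[
\int_1^\infty\|(A-A^<)(t,t\,\cdot)\|_2\,dt\les\int_1^\infty t^{-\frac32}K^{-\frac12}dt<\infty .
\]
Hence $B_+(t,\xi)-B^<(t,\xi)$ has a finite limit for almost every $\xi$.

Given $\eta>0$, take $N_0$ and $T_0$ from Proposition \ref{prop:tight}. Let $T$ be so large that $X(T)\le T^{1/50}$. For $t\ge T$ put
\[
g(t)=e^{i\sigma(B^<(t,D)-B^<(T,D))}e^{iT\bra D}\cP(T)u(T),\qquad\tilde u(t)=e^{-it\bra D}g(t).
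\]
Then $\|\widehat g(t)\|_\infty\les t^{3/100}$, and $\|\bra x^kg(t)\|_2\les t^{k/5}$ for $k\le4$. We convolve $g$ with \eqref{stat} and expand the phase to first order. This gives
\begin{equation}\label{asy}
\tilde u(t,x)=t^{-\frac32}e^{-i\sqrt{t^2-|x|^2}}k_0(x/t)\,\widehat g\big(t,v^{-1}(x/t)\big)+\mathcal R,
\end{equation}
where $t^{3/2}\|\mathcal R\|_\infty+\|\mathcal R\|_2\les t^{-1}\|\bra x^2g\|_1\les t^{-1/5}$. In particular $\|\tilde u\|_\infty+\|v(D)\tilde u\|_\infty\les t^{-\frac32+\frac3{100}}$. By \eqref{errE}, $\|P_{\le4N_0}\cE\|_1\les1$. Therefore
\[
|\bra{\cE,\tilde u}|+\|\cV[A-A^<]\tilde u\|_2\les K^{-\frac12}t^{-\frac32+\frac3{100}}=t^{-1-\frac1{50}}.
\]

For the low frequencies, the Fourier transform of $e^{it\bra D}\big(A^<_\mu(t,x)-A^<_\mu(t,tv(D))\big)\tilde u$ is
\[
\int\widehat{A^<_\mu}(\zeta)\Big(e^{it(\bra\xi-\bra{\xi-\zeta})}\widehat g(\xi-\zeta)-e^{itv(\xi)\cdot\zeta}\widehat g(\xi)\Big)\frac{d\zeta}{(2\pi)^3}.
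\]
Its $L^2$ norm is $\les tK^3+K^2t^{1/5}\les t^{-3/2}$. The operator $[v(D),\bA^<]$ has norm $O(K^2)$. Hence $\|(\cV[A^<]+\sigma\p_tB^<(t,D))\tilde u\|_2\les t^{-3/2}$.

These bounds and Lemma \ref{lem:u} give $|\frac d{dt}\bra{u,\tilde u}|\les t^{-1-1/50}$. The norm $\|\tilde u\|_2$ is constant and $\|u\|_2$ converges. So, for $T$ large,
\begin{equation}\label{close}
\sup_{t\ge T}\|u(t)-\tilde u(t)\|_2\le2\eta .
\end{equation}
Since $\eta$ is arbitrary, $e^{-i\sigma B^<(t,D)}\phi(t)$ is Cauchy in $L^2$. By dominated convergence, $e^{-i\sigma B_+(t,D)}\phi(t)$ converges as well. We conjugate its second component and use $B_-(t,\xi)=B_+(t,-\xi)$ and \eqref{disp}. This proves \eqref{sc-d} in $L^2$. The convergence holds in $H^{40}$ by the uniform tail bound \eqref{tail}.

The map $f\mapsto t^{-3/2}k_0(x/t)f(v^{-1}(x/t))$ is a fixed multiple of an isometry of $L^2$, and $B_+(t,v^{-1}(x/t))=S(t,x)$. So \eqref{sc-x} follows from \eqref{asy} and \eqref{close}. Finally, a gauge transformation multiplies $\psi$ by $e^{i\Xi(t,x)}$ and adds $\Xi(t,x)-\Xi(0,0)$ to $S$. Hence \eqref{sc-x} holds in every gauge, with $f_\theta$ multiplied by a constant.

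\section{Asymptotic behavior for the gauge fields}\label{sec:maxwell}

Fix $\lam$. Since $\fN_\lam\in L^1L^2$, the function $e^{it|D|}Z^\rad_\lam(t)$ converges in $L^2$. By \eqref{near}, \eqref{disp} and the uniform $H^s$ bound, $U^\nr_\lam(t)\to0$ in $L^2$. Thus $P_\lam A_0\to0$ in $L^2$, and $Z_\lam$ approaches a free half-wave in $L^2$.

The bound $\|U_\lam\|_2\les\lam^{-1/2}\bra\lam^{-s-1/2}$ is uniform in time. By dominated convergence we can therefore sum over $\lam$ in $\dot H^k$ for $\frac12<k\le s$, which gives \eqref{sc-m}. A free half-wave with frequency localized $L^2$ data tends to zero in $L^\infty$, by density. Since $\|U_\lam\|_\infty\les\lam\bra\lam^{-2}$, we also get $\|A(t)\|_\infty\to0$. This completes the proof of Theorem \ref{mainthm}.

\end{document}
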